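\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Rsp}{\mathbb{R}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\dH}{\mathrm{d}_{\mathrm{H}}}
\newcommand{\dbL}{\mathrm{d}_{\mathrm{bL}}}
\newcommand{\rotund}{\mathrm{rotund}}
\newcommand{\mean}{\mathrm{mean}}
\newcommand{\const}{\mathrm{const}}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\nr}[1]{\|#1\|}

\title[Reconstruction of polytopes in near-linear time]{On the reconstruction of convex polytopes\\ from normals and areas in near-linear time}
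\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Minkowski, a convex polytope is determined up to translation by the outer normals and the areas of its $N$ facets. We show that in dimension three this polytope can be computed in time linear in $N$, up to a factor that is polylogarithmic in $N$, in the accuracy and in the conditioning of the data. In any fixed dimension, polylogarithmically many Newton steps are enough. The same bounds hold for semi-discrete optimal transport from a log-concave density. The proof rests on an estimate for the remainder of Newton's method that does not depend on the number, the size or the shape of the facets.
\end{abstract}

\maketitle

\section{Introduction}

Some measurements describe the orientation of a surface and say nothing about its position. Examples are extended Gaussian images \cite{little}, areas of shadows \cite{gkm}, and the output of the sensors considered by Abdallah and M\'erigot \cite{am}. When the surface is convex, the reconstruction methods for such data share their last step. One is given unit vectors $\n_1,\dots,\n_N$ and positive numbers $a_1,\dots,a_N$, and one has to build a polytope whose facet with outer normal $\n_i$ has area $a_i$. Minkowski \cite{min} proved that this polytope exists, and is unique up to translation, when the normals span the space and $\sum_i a_i\n_i=0$.

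In the plane, it suffices to sort the normals. In dimension three, one faces a system of $N$ nonlinear equations, and even the combinatorics of the solution is unknown. How long does it take to solve this system? In \cite{am}, $N$ is the number of measurements and is very large. We show here that, up to logarithmic factors, solving the system costs no more than intersecting $N$ half-spaces does in the worst case.

\subsection*{Related work}
Minkowski's existence proof is variational, and numerical methods have been derived from it \cite{little,lachand}. Gritzmann and Hufnagel \cite{gritz} proved that the problem can be solved to high accuracy in polynomial time when the dimension is fixed, and that it is $\#$P-hard otherwise. They use the ellipsoid method in $N$ variables, whose iteration bound alone is at least quadratic in $N$. A continuation method for the smooth problem was recently studied in \cite{llt}. The stability estimates of Diskant \cite{diskant} and Hug--Schneider \cite{hug}, refined in \cite{am} and by B\"or\"oczky, Machado and Ramos \cite{bmr}, tell how accurately the areas have to be matched.

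Semi-discrete optimal transport is a close relative of Minkowski's problem \cite{aha,glsy}. The method of Oliker and Prussner \cite{op} moves one facet at a time, and the known bounds on the number of moves are polynomial in $N$ and in the inverse of the accuracy $\eta$, see \cite{mt}. The damped Newton method of Kitagawa, M\'erigot and Thibert \cite{kmt} is very fast in practice. It shortens each step until no cell becomes too small, and its proven rate deteriorates with $N$. In the plane, Agarwal, Raghvendra, Shirzadian and Yao \cite{arsy} reach an additive error $\eta$ on the transport cost in time $O(N^4\log N\log(1/\eta))$, for general densities. For neither problem do we know an earlier bound that is subquadratic in $N$ and polylogarithmic in $1/\eta$.

Several of our ingredients are classical. The Brunn--Minkowski inequality was applied to the cells of these problems in \cite{glsy}. Playing a one-sided pointwise bound against the total mass is the mechanism of the Alexandrov--Bakelman--Pucci estimate. The relation between the Hessian of the volume and a Laplacian goes back to Hilbert and Alexandrov, see \cite{izm,svh}. A uniform spectral gap for this operator was proved for symmetric bodies by Kolesnikov and Milman \cite{km}.

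\subsection*{Contributions}
We count operations in the real RAM model, where arithmetic operations, comparisons and roots have unit cost. The quantity $\rotund(a)$, taken from \cite{am} and recalled in \S\ref{subsec:rotund}, measures how far the normals are from lying in a hyperplane.

\begin{theorem*}[Theorem~\ref{th:main}]
Let $\n_1,\dots,\n_N$ be unit vectors of $\Rsp^d$ at mutual distance at least $\varrho$. Let $a_1,\dots,a_N$ be positive numbers with sum one, such that $\sum_i a_i\n_i=0$ and $\rotund(a)\geq\vartheta>0$. Given $\eta\in(0,\frac12)$, put $\Lambda=\log(N/(\varrho\vartheta\eta))$. One can compute a polytope with facet normals $\n_i$, whose facet areas $A_i$ satisfy
\[ \sum_i |A_i-a_i|\leq\eta, \]
in $\const(d)\,\Lambda^3$ Newton steps and in expected time $\const(d)\,N^{\lfloor d/2\rfloor}\Lambda^7$.
\end{theorem*}

For $d=3$ the running time is $N\Lambda^7$, which is optimal up to the power of $\Lambda$. In general, $N^{\lfloor d/2\rfloor}$ is the order of the largest number of vertices of a polytope with $N$ facets. If one asks for a Hausdorff approximation, the dependence on $\varrho$ disappears (Corollary~\ref{cor:haus}), so that a convex body of $\Rsp^3$ can be reconstructed from $N$ random normals in near-linear time. The method also computes in near-linear time the optimal transport from the uniform measure on a convex polygon to $N$ weighted points (Theorem~\ref{th:ot}).

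The proof has two parts. We first show that a Newton step which is meant to change each area by at most a small fraction of its value does so up to a quadratic error in the $\ell^1$ norm, with a constant independent of $N$ (Theorem~\ref{th:quad}). Such a step may destroy some facets, and we make no attempt to prevent this. We then show that lost facets can be put back with a tiny area and regrown all together, in such a way that only a small proportion of them is lost again (Proposition~\ref{prop:round}).

\subsection*{Notation}
The dimension $d\geq3$ is fixed. We write $\nr{\cdot}$ for the Euclidean norm, $\B(x,r)$ for balls, $\Haus^k$ for the $k$-dimensional Hausdorff measure and $\dH$ for the Hausdorff distance. Products, quotients, absolute values and inequalities between vectors of $\Rsp^N$ are taken coordinatewise, and $z\cdot z'$ is the scalar product. We put $\one=(1,\dots,1)$ and $t_+=\max(t,0)$. For a positive semidefinite matrix $M$, $\nr{z}_M^2=z\cdot Mz$. The letters $c$ and $C$ denote positive constants that may change from line to line.

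\section{Minkowski problem and the area map}
\label{sec:area}

Let $\n_1,\dots,\n_N$ be distinct unit vectors that are not contained in a closed hemisphere.

\begin{definition}
For $h\in\Rsp^N$ we put
\[ P(h)=\{y\in\Rsp^d;\ y\cdot\n_i\leq h_i\text{ for all }i\},\qquad F_i(h)=\{y\in P(h);\ y\cdot \n_i=h_i\}. \]
The volume of $P(h)$ is denoted $V(h)$. The \emph{area map} $A:\Rsp^N\to\Rsp^N$ is defined by $A_i(h)=\Haus^{d-1}(F_i(h))$.
\end{definition}

The vector $A(h)$ depends only on the polytope $P(h)$. Translating this polytope by $y$ amounts to adding to $h$ the vector $\ell_y=(y\cdot\n_i)_i$. We denote by $\Lin$ the space of these vectors. For $g\in\Rsp^N$ we put $\mean(g)=\sum_i g_i\n_i$, so that $\nr{\mean(g)}\leq\nr{g}_1$. On the open set where $P(h)$ has non-empty interior, $V$ is of class $\mathcal C^1$ and
\begin{equation}\label{eq:vol}
\nabla V(h)=A(h),\qquad h\cdot A(h)=d\,V(h),\qquad \mean(A(h))=0,
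\end{equation}
see \cite[\S5.1 and \S7.5]{schneider}.

\subsection{Derivative of the area map}
Suppose that all the areas $A_i(h)$ are positive, and let $\theta_{ij}$ be the angle between $\n_i$ and $\n_j$. Inside its hyperplane, the facet $F_i$ is defined by inequalities with right-hand sides $(h_j-h_i\cos\theta_{ij})/\sin\theta_{ij}$. Each $(d-2)$-face of $F_i$ comes from exactly one of these inequalities, because it lies in exactly two facets of $P(h)$. The first formula in \eqref{eq:vol}, applied in dimension $d-1$, shows that $A$ is differentiable at $h$. Its Jacobian matrix $H$ is symmetric, with
\begin{equation}\label{eq:H}
H_{ij}=\frac{\Haus^{d-2}(F_i\cap F_j)}{\sin\theta_{ij}}\geq0\quad(i\neq j),\qquad H_{ii}=-\sum_{j\neq i}H_{ij}\cos\theta_{ij},
\end{equation}
where $H_{ij}=0$ if the two facets do not meet. Since $A$ is homogeneous of degree $d-1$ and invariant under translations,
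\begin{equation}\label{eq:euler}
Hh=(d-1)A(h),\qquad H\ell_y=0 .
\end{equation}

The next lemma says that the linearization can underestimate an area only slightly.

\begin{lemma}\label{lem:onesided}
Suppose that $A=A(h)$ has positive coordinates. Let $z\in\Rsp^N$ and $f=Hz/A$. If $\nr{f}_\infty\leq1$, then $A(h+z)\leq A+Hz+Af^2$.
\end{lemma}

\begin{proof}
The right-hand side is positive, so we may fix an index $i$ with $A_i(h+z)>0$. The constraints defining $F_i$ are jointly linear in $(y,h)$. Hence
\[ F_i(h+tz)\supseteq(1-t)F_i(h)+tF_i(h+z),\qquad 0\leq t\leq1, \]
and the Brunn--Minkowski inequality gives
\[ \log A_i(h+tz)\geq(1-t)\log A_i(h)+t\log A_i(h+z). \]
Differentiating at $t=0$, we get $A_i(h+z)\leq A_ie^{f_i}\leq A_i(1+f_i+f_i^2)$.
\end{proof}

\subsection{Rotundity and stability}
\label{subsec:rotund}
The \emph{weak rotundity} of a non-negative vector $a\in\Rsp^N$ is
\[ \rotund(a)=\min_{\nr{y}=1}\sum_i a_i\,(y\cdot\n_i)_+ . \]
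It is a concave function of $a$, and it is $1$-Lipschitz for the $\ell^1$ norm. When $a=A(h)$, the sum above is the area of the projection of $P(h)$ on $y^\perp$. We use two known results.

\begin{theorem*}[Cheng--Yau \cite{cy}, see also {\cite[\S3.1]{am}}]
If $\nr{A(h)}_1\leq C$ and $\rotund(A(h))\geq c>0$, then the inradius of $P(h)$ is bounded from below, and its circumradius from above, by positive constants depending only on $c$, $C$ and $d$.
\end{theorem*}

\begin{theorem*}[Diskant, Hug--Schneider {\cite[Theorem 3.1]{hug}}]
Let $K,L$ be convex bodies with inradius at least $r$ and circumradius at most $R$, and let $\mu_K,\mu_L$ be their surface area measures. Then
\[ \min_{x\in\Rsp^d}\dH(K+x,L)\leq\const(r,R,d)\,\dbL(\mu_K,\mu_L)^{1/d}. \]
\end{theorem*}

Here $\dbL$ is the bounded-Lipschitz distance. The surface area measure of $P(h)$ is $\sum_iA_i(h)\delta_{\n_i}$, so for two polytopes $P(h)$ and $P(h')$ this distance is at most $\nr{A(h)-A(h')}_1$.

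\section{Linearization of Minkowski problem}
\label{sec:lin}

Fix $0<r<R$. We call $h$ \emph{regular} if all the areas $A_i(h)$ are positive and $\B(0,r)\subseteq P(h)\subseteq\B(0,R)$. In this case $r\leq h_i\leq R$ for all $i$. In this section $h$ is regular and $A=A(h)$. The constants $c,C$ depend only on $d$, $r$ and $R$.

\begin{theorem}\label{th:quad}
Let $z\in\Rsp^N$ be such that $|Hz|\leq cA$. Then a translate of $P(h+z)$ lies between $\B(0,r/2)$ and $\B(0,2R)$, and
\[ \nr{A(h+z)-A(h)-Hz}_1\leq C\sum_i\frac{(Hz)_i^2}{A_i}. \]
\end{theorem}

No assumption is made on the number of facets, on their shapes or on the angles between them. The polytopes $P(h)$ and $P(h+z)$ may have very different combinatorics.

If the total area were conserved, the theorem would follow at once from Lemma~\ref{lem:onesided}. In \S\ref{subsec:mass} we replace the conservation of area by a differential identity for the volume. This produces one extra term, which is controlled by the spectral gap of \S\ref{subsec:gap}. Throughout, we write
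\[ f=Hz/A,\qquad \chi^2=\sum_iA_if_i^2 . \]

\subsection{A substitute for the conservation of area}
\label{subsec:mass}

\begin{lemma}\label{lem:gronwall}
If $\nr{z}_\infty\leq r/2$ and $\nr{f}_\infty\leq1$, then $\B(0,r/2)\subseteq P(h+z)\subseteq\B(0,2R)$ and
\[ \nr{A(h+z)-A-Hz}_1\leq C\left(\chi^2+|z\cdot Hz|\right). \]
\end{lemma}

\begin{proof}
For $t\in[0,1]$ we have $h/2\leq h+tz\leq3h/2$, which gives the inclusions. Put
\[ \Delta(t)=A+tHz-A(h+tz),\qquad\phi(t)=(h+tz)\cdot\Delta(t). \]
By Lemma~\ref{lem:onesided}, $\Delta(t)\geq-Af^2$, so that $|\Delta(t)|\leq\Delta(t)+2Af^2$. Taking the scalar product with $h+tz$ gives
\begin{equation}\label{eq:phi}
\frac r2\nr{\Delta(t)}_1\leq\phi(t)+3R\chi^2 .
\end{equation}
By \eqref{eq:vol}, $\phi(t)=(h+tz)\cdot(A+tHz)-d\,V(h+tz)$. By \eqref{eq:euler} and the symmetry of $H$, $h\cdot Hz=(d-1)\,z\cdot A$. Therefore
\begin{align*}
\phi'(t)&=d\,z\cdot A+2t\,z\cdot Hz-d\,z\cdot A(h+tz)\\
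&=d\,z\cdot\Delta(t)-(d-2)\,t\,z\cdot Hz .
\end{align*}
Since $\phi(0)=0$, inequality \eqref{eq:phi} becomes
\[ \frac r2\nr{\Delta(t)}_1\leq3R\chi^2+\frac d2|z\cdot Hz|+\frac{dr}2\int_0^t\nr{\Delta(s)}_1\,ds, \]
and we conclude with Gronwall's lemma.
\end{proof}

\subsection{Spectral gap}
\label{subsec:gap}
Put $w=A/h$ and $W=\diag(w)$, and consider the scalar product $\langle z,z'\rangle=z\cdot Wz'$. The operator $T=W^{-1}H$ is self-adjoint for this product. It vanishes on $\Lin$, and $Tz=hf$.

Let $\Gamma$ be the $d\times d$ matrix $\sum_iw_i\n_i\n_i^{\mathsf T}$. Every projection of $P(h)$ contains a ball of radius $r$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:gram}
y\cdot\Gamma y\geq\frac{\left(\sum_iA_i|y\cdot\n_i|\right)^2}{R\,\nr{A}_1}\geq c\nr{y}^2 .
\end{equation}
The orthogonal projection of $z$ on $\Lin$ is $\ell_y$ with $y=\Gamma^{-1}\mean(wz)$. By \eqref{eq:gram}, this projection has norm at most $C$ as an operator on $\ell^\infty$.

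\begin{proposition}\label{prop:gap}
If $z$ is orthogonal to $\Lin$ for $\langle\cdot,\cdot\rangle$, then $\nr{z}_\infty\leq C\nr{f}_\infty$. The kernel of $T$ is $\Lin$, and its other eigenvalues have modulus at least $c$.
\end{proposition}

\begin{proof}
We first show that $\min_y\nr{z-\ell_y}_\infty\leq C\nr{f}_\infty$ for every $z$. After subtracting an element of $\Lin$ and rescaling, we may suppose that
\[ \nr{z}_\infty=\min_y\nr{z-\ell_y}_\infty=r/2 . \]
We have to bound $\delta=\nr{f}_\infty$ from below, and we may assume that $\delta\leq1$. Lemma~\ref{lem:gronwall}, applied to $z$ and to $-z$, gives $\nr{A(h\pm z)-A}_1\leq C\delta$. By the theorem of Diskant and Hug--Schneider, there are $y_\pm\in\Rsp^d$ such that
\[ \dH(P(h\pm z),P(h)+y_\pm)\leq C\delta^{1/d}. \]
In the direction $\n_i$, the support function of $P(h)$ equals $h_i$, and that of $P(h\pm z)$ is at most $h_i\pm z_i$. It follows that
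\begin{equation}\label{eq:pm}
z\geq\ell_{y_+}-C\delta^{1/d}\one,\qquad -z\geq\ell_{y_-}-C\delta^{1/d}\one .
\end{equation}
Adding these inequalities, we see that $y_++y_-$ lies in $C\delta^{1/d}P(\one)$. Since $rP(\one)\subseteq P(h)\subseteq\B(0,R)$, this gives $\nr{y_++y_-}\leq C\delta^{1/d}$. Going back to \eqref{eq:pm}, we obtain $r/2\leq\nr{z-\ell_{y_+}}_\infty\leq C\delta^{1/d}$, as required.

If $z$ is orthogonal to $\Lin$, it is obtained from any $z-\ell_y$ by removing the projection on $\Lin$. Hence $\nr{z}_\infty\leq C\min_y\nr{z-\ell_y}_\infty\leq C\nr{f}_\infty$. If moreover $z\neq0$ and $Tz=\lambda z$, then $f=\lambda z/h$, and we get $|\lambda|\geq c$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:quad}}
Subtracting an element of $\Lin$ from $z$ only translates $P(h+z)$, so we may suppose that $z$ is orthogonal to $\Lin$. By Proposition~\ref{prop:gap}, $\nr{z}_\infty\leq r/2$ if the constant $c$ in the statement is small enough. By the same proposition,
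\[ |z\cdot Hz|=|\langle z,Tz\rangle|\leq C\langle Tz,Tz\rangle=C\sum_iA_ih_if_i^2\leq C\chi^2 . \]
The theorem now follows from Lemma~\ref{lem:gronwall}. \qed

\section{Fast reconstruction}
\label{sec:algo}

We can now prove the main theorem. From here on, $c$ and $C$ depend on $d$ only.

\begin{theorem}\label{th:main}
Suppose that $\nr{\n_i-\n_j}\geq\varrho>0$ for $i\neq j$. Let $a\in\Rsp^N$ have positive coordinates, with $\nr{a}_1=1$, $\mean(a)=0$ and $\rotund(a)\geq\vartheta>0$. Let $\eta\in(0,\frac12)$ and $\Lambda=\log(N/(\varrho\vartheta\eta))$. There is a randomized algorithm that returns $h$ such that all the $A_i(h)$ are positive and
\[ \nr{A(h)-a}_1\leq\eta . \]
It performs at most $C\Lambda^2\log(1/\eta)$ Newton steps, and its expected running time is at most $CN^{\lfloor d/2\rfloor}\Lambda^7$.
\end{theorem}

To obtain every area with relative error $\eta$, one replaces $\eta$ by $\eta\min_ia_i$. Randomness is used only to solve linear systems.

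We normalize the data in \S\ref{subsec:normal} and describe one step in \S\ref{subsec:step}. In \S\ref{subsec:round} we group the steps into rounds, each of which reduces the error by a constant factor. The cost of a step is bounded in \S\ref{subsec:cost}.

\subsection{Normalization}
\label{subsec:normal}
We first reduce to the case $\vartheta\geq c$, using the rounding procedure of Betke and Henk \cite{bh}. The zonotope $Z=\sum_i[-a_i\n_i,a_i\n_i]$ has support function $\sum_ia_i|y\cdot\n_i|=2\sum_ia_i(y\cdot\n_i)_+$, so it lies between $\B(0,2\vartheta)$ and $\B(0,1)$.

For $k=1,\dots,d$, choose $u_k\neq0$ orthogonal to $p_1,\dots,p_{k-1}$, and then a point $p_k\in Z$ that maximizes the scalar product with $u_k$. This takes time $CN$. If $x=\sum_jx_jp_j$ lies in $Z$, the inequality $|u_k\cdot x|\leq u_k\cdot p_k$ gives $|x_k|\leq1+\sum_{j>k}|x_j|$. Let $U$ be the linear map that sends $(p_k)$ to the canonical basis. Then $UZ$ contains the unit cross-polytope and is contained in $[-2^d,2^d]^d$. In particular $\nr{U}\leq C/\vartheta$ and $\nr{U^{-1}}\leq C$.

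Define new data by $a_i'\n_i'=s\,U(a_i\n_i)$, where $s\in[c,C]$ is such that $\nr{a'}_1=1$. They have zero mean, rotundity at least $c$ and separation at least $c\vartheta\varrho$, and $a'\geq ca$. A linear map $L$ acts on the vectors $A_i\n_i$ of a polytope by the matrix $|\det L|L^{-\mathsf T}$, and every invertible matrix has this form. A polytope with normals $\n_i'$ and areas $A_i'$ therefore has a linear image with normals $\n_i$ and areas $A_i=A_i'a_i/a_i'$, and $\nr{A-a}_1\leq C\nr{A'-a'}_1$. So it is enough to treat the new data, with $c\eta$ in place of $\eta$.

We assume from now on that $\vartheta\geq c$. Multiplying $\Lambda$ by a bounded factor, we also assume that it is an integer, that $\Lambda\geq\Lambda_0$, and that $N$, $1/\varrho$ and $1/\eta$ are at most $2^\Lambda$. We set
\begin{equation}\label{eq:param}
\tau=\frac{c_0}{\Lambda},\qquad\gamma=2^{-2\Lambda},\qquad\kappa=2^{-6d\Lambda},\qquad\xi=\kappa^2 .
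\end{equation}
The constant $c_0$ will be chosen small, and then $\Lambda_0$ large, both depending on $d$ only. The constants $c,C$ do not depend on these choices.

The algorithm starts from $P(\one)$. This polytope contains $\B(0,1)$. It is contained in $\B(0,1/\vartheta)$, since each of its points satisfies $\vartheta\nr{y}\leq\sum_ia_i(y\cdot\n_i)_+\leq1$. Its facet $F_i(\one)$ contains the $(d-1)$-dimensional ball with center $\n_i$ and radius $\varrho/2$, because $\tan(\theta_{ij}/2)\geq\varrho/2$.

We call \emph{target} any point $b$ of the segment joining $A(\one)$ to $a$. A target is non-negative and has zero mean, with $\nr{b}_1\leq C$ and $\rotund(b)\geq c$. To \emph{center} $h$ means to translate $P(h)$ so that the origin is the center of a largest inscribed ball. By the theorem of Cheng and Yau, there are $\delta_1,r,R>0$, depending on $d$ only, with the following property:
\begin{equation}\label{eq:class}
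\begin{gathered}
\text{if $h$ is centered and $\nr{A(h)-b}_1\leq\delta_1$ for some target $b$,}\\
\text{then }\B(0,r)\subseteq P(h)\subseteq\B(0,R).
\end{gathered}
\end{equation}
We call $h$ \emph{admissible} if it is regular for these values of $r$ and $R$, and $A_i(h)\geq\kappa$ for all $i$. After centering, the vector $\one$ is admissible.

\subsection{One Newton step}
\label{subsec:step}
Let $h$ be admissible, $A=A(h)$, and let $g\in\Rsp^N$ satisfy $|g|\leq A$. The following \emph{step in the direction $g$} tries to add $\tau g$ to the areas.
\begin{enumerate}
\item Put $\bar g=g-w\ell_y$ with $y=\Gamma^{-1}\mean(g)$. Then $\mean(\bar g)=0$, so $\bar g$ is in the range of $H$ by Proposition~\ref{prop:gap}.
\item Compute a vector $z$ such that $|Hz-\tau\bar g|\leq\xi A$.
\item Put $\tilde h_i=\max\{x\cdot\n_i;\ x\in P(h+z)\}$. Center $\tilde h+\gamma\one$ and return the result $h'$.
\end{enumerate}
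The purpose of the third operation is to put back the facets that have disappeared.

\begin{lemma}\label{lem:step}
The vector $A'=A(h')$ has the following properties.
\begin{itemize}
\item[(a)] $A'_i\geq\kappa$ for all $i$.
\item[(b)] $\nr{A'-A-\tau g}_1\leq C\left(\tau\nr{\mean(g)}+\tau^2\nr{g}_1+\gamma\right)$.
\item[(c)] $A'\geq(1-\epsilon)(A+\tau g)-q$, for a number $\epsilon\in[0,1]$ and a vector $q\geq0$ with
\[ \epsilon\leq C(\tau\nr{g}_1+\gamma),\qquad\nr{q}_1\leq C(\tau^2\nr{g}_1+\xi). \]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:gram}, $|\bar g-g|\leq C\nr{\mean(g)}A$, and $\nr{\mean(g)}\leq\nr{g}_1\leq C$. Hence
\[ |Hz|\leq\tau|g|+(C\tau\nr{g}_1+\xi)A\leq C\tau A, \]
and Theorem~\ref{th:quad} applies when $c_0$ is small. Since $g_i^2/A_i\leq|g_i|$, it gives
\[ \nr{A(h+z)-A-Hz}_1\leq C(\tau^2\nr{g}_1+\xi). \]
Writing $\tilde A=A(h+z)$, we deduce that
\begin{equation}\label{eq:tildeA}
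|\tilde A-A-\tau g|\leq C\tau\nr{\mean(g)}A+q,\qquad\nr{q}_1\leq C(\tau^2\nr{g}_1+\xi).
\end{equation}

We turn to the third operation. We have $P(\tilde h)=P(h+z)$, and none of the faces $F_i(\tilde h)$ is empty. The inclusion
\[ F_i(\tilde h+\gamma\one)\supseteq F_i(\tilde h)+\gamma F_i(\one) \]
shows that $A'\geq\tilde A$ and that $A_i'\geq c(\gamma\varrho)^{d-1}\geq\kappa$. This proves (a). By Theorem~\ref{th:quad}, we may suppose after a translation that $\B(0,r/2)\subseteq P(\tilde h)\subseteq\B(0,2R)$. Then $P(\tilde h+\gamma\one)\subseteq(1+2\gamma/r)P(\tilde h)$. The surface area of convex bodies is monotone under inclusion, so
\[ \nr{A'-\tilde A}_1=\nr{A'}_1-\nr{\tilde A}_1\leq C\gamma . \]
Properties (b) and (c) now follow from \eqref{eq:tildeA}, because $\xi\leq\gamma$ and $A\leq2(A+\tau g)$.
\end{proof}

\subsection{Growing the missing facets}
\label{subsec:round}
Let $h^0$ be admissible, let $b$ be a target, and put $e=b-A(h^0)$. We would like to follow the path $t\mapsto A(h^0)+te$. A step can only change an area by a fraction $\tau$ of its value, and some areas may be as small as $\kappa$. We therefore let $t$ grow geometrically, starting below $\kappa$. Put
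\[ t_k=\tfrac12(1+\tau)^{k-J},\qquad 0\leq k\leq J, \]
where $J$ is the least integer such that $t_0\leq\kappa$. Then
\begin{equation}\label{eq:times}
t_{k+1}-t_k=\tau t_k,\qquad\sum_{k<J}\tau t_k\leq\frac12,\qquad t_0\geq\frac\kappa2,\qquad J\leq\frac{C\Lambda}\tau .
\end{equation}

A \emph{round} consists of $J$ steps. For $k=0,\dots,J-1$, with $A^k=A(h^k)$, the vector $h^{k+1}$ is obtained from $h^k$ by a step in the direction $g^k$, where
\[ g^k_i=\operatorname{sign}(e_i)\,\min\left(t_k|e_i|,\,A^k_i\right). \]
The idea is that each step loses a proportion $C\tau^2$ of the area that is being grown. Over a whole round this proportion adds up to $CJ\tau^2\leq Cc_0$.

\begin{proposition}\label{prop:round}
One can choose $c_0$, $\Lambda_0$ and a constant $\delta_0>0$, depending on $d$ only, so that the following holds. If $\nr{A(h^0)-b}_1\leq\delta$ with $2^{-\Lambda}\leq\delta\leq\delta_0$, then all the $h^k$ are admissible, and
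\[ \nr{A(h^J)-b}_1\leq\tfrac34\delta . \]
\end{proposition}

\begin{proof}
We take $\delta_0\leq\min(1,\delta_1/2)$. Once $c_0$ is fixed, \eqref{eq:param} and \eqref{eq:times} show that for $\Lambda_0$ large enough
\begin{equation}\label{eq:small}
J\tau^2\leq Cc_0,\qquad J\gamma\leq c_0\delta,\qquad\xi\leq\tau^2t_0\delta,\qquad t_0\leq c_0 .
\end{equation}
We follow two quantities. The first is the shortfall of the facets that have to grow, and the second is the deviation from the path:
\[ s_k=\sum_{i:\,e_i>0}(t_ke_i-A_i^k)_+,\qquad E^k=A^k-A^0-t_ke . \]
We argue by induction. Suppose that $h^0,\dots,h^{j-1}$ are admissible for some $j\leq J$, so that Lemma~\ref{lem:step} applies to the steps $k<j$. Note that $\nr{g^k}_1\leq t_k\delta$.

\smallskip
\emph{The shortfall.} We have $s_0=0$, since $t_0e_i\leq\kappa\leq A^0_i$. Let $e_i>0$. Considering separately the cases $g_i^k=t_ke_i$ and $g_i^k=A_i^k$, we find that
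\[ t_{k+1}e_i-(A_i^k+\tau g_i^k)\leq(1+\tau)(t_ke_i-A_i^k)_+ . \]
With Lemma~\ref{lem:step}(c), this gives
\[ (t_{k+1}e_i-A_i^{k+1})_+\leq(1+\tau)(t_ke_i-A_i^k)_++\epsilon\,t_{k+1}e_i+q_i . \]
We sum over $i$ and divide by $t_{k+1}\delta=(1+\tau)t_k\delta$. Using $\xi\leq\tau^2t_0\delta$, we get
\[ \frac{s_{k+1}}{t_{k+1}\delta}\leq\frac{s_k}{t_k\delta}+C\left(\tau t_k\delta+\gamma+\tau^2\right). \]
Summing over $k$ with the help of \eqref{eq:times} and \eqref{eq:small}, we obtain
\begin{equation}\label{eq:short}
s_k\leq C(\delta_0+c_0)\,t_k\delta\qquad(k\leq j).
\end{equation}

\smallskip
\emph{The deviation.} Let $e_i<0$. Then $|e_i|\leq A_i^0$ because $b_i\geq0$, and so $A^0_i+t_ke_i\geq|e_i|/2$. Since $2t_k\leq1$, it follows that
\[ |g_i^k-t_ke_i|=(t_k|e_i|-A_i^k)_+\leq2t_k\left(|e_i|/2-A_i^k\right)_+\leq2t_k|E_i^k| . \]
The indices with $e_i>0$ contribute exactly $s_k$ to $\nr{g^k-t_ke}_1$. As $e$ has zero mean,
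\[ \nr{\mean(g^k)}\leq\nr{g^k-t_ke}_1\leq s_k+2t_k\nr{E^k}_1 . \]
Now $E^{k+1}-E^k=(A^{k+1}-A^k-\tau g^k)+\tau(g^k-t_ke)$. Lemma~\ref{lem:step}(b), the bound \eqref{eq:short} and the inequality $\tau\leq c_0$ give
\[ \nr{E^{k+1}}_1\leq(1+C\tau t_k)\nr{E^k}_1+C(\delta_0+c_0)\,\tau t_k\delta+C\gamma . \]
We have $\nr{E^0}_1\leq t_0\delta$, and the product of the factors $1+C\tau t_k$ is bounded by a constant by \eqref{eq:times}. Using \eqref{eq:small} again, we get
\[ \nr{E^j}_1\leq C(\delta_0+c_0)\,\delta\leq\delta/4, \]
provided that $\delta_0$ and $c_0$ are small enough.

\smallskip
\emph{Conclusion.} Since $A^j-b=E^j-(1-t_j)e$, we have $\nr{A^j-b}_1\leq2\delta\leq\delta_1$. By \eqref{eq:class} and Lemma~\ref{lem:step}(a), the vector $h^j$ is admissible, which completes the induction. For $j=J$ we have $t_J=1/2$, and the same identity gives $\nr{A^J-b}_1\leq\delta/4+\delta/2$.
\end{proof}

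\subsection{Cost of a step}
\label{subsec:cost}
A step requires two intersections of $N$ half-spaces. A largest inscribed ball is found in time $CN$ by linear programming \cite{megiddo}. The intersection, with a triangulation of its faces, is then computed in time $C(N\log N+N^{\lfloor d/2\rfloor})$ \cite{chazelle}. This yields $A$ and $H$ within the same bound. Each number $\tilde h_i$ is obtained in time $C\log N$ after preprocessing when $d=3$ \cite{em}, and in time $CN$ when $d\geq4$ \cite{megiddo}. The geometric part of a step thus takes time $CN^{\lfloor d/2\rfloor}\log N$.

The matrix $H$ has at most $CN^{\lfloor d/2\rfloor}$ non-zero entries, by Euler's formula when $d=3$ and trivially when $d\geq4$. It is indefinite, but we can reduce to the following result.

\begin{theorem*}[Spielman--Teng \cite{st}, Koutis--Miller--Peng \cite{kmp}]
Let $M$ be a symmetric diagonally dominant $N\times N$ matrix with non-negative diagonal and $\nu\geq N$ non-zero entries. Given $u=Mx^*$ and $\sigma\in(0,\frac12)$, one can compute $x$ such that $\nr{x-x^*}_M\leq\sigma\nr{x^*}_M$ in expected time $O(\nu\log^3N\log(1/\sigma))$.
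\end{theorem*}

\begin{lemma}\label{lem:solve}
The second operation of a step can be done in expected time $CN^{\lfloor d/2\rfloor}\Lambda^4$.
\end{lemma}

\begin{proof}
Put $M=dW-H$ and $D=\diag(h)$. By \eqref{eq:H} and \eqref{eq:euler}, the symmetric matrix $D(M-W)D$ has non-positive off-diagonal entries and zero row sums. It is a graph Laplacian. Hence $M\succeq W$, and the eigenvalues of $T$ are at most $d-1$. Moreover $DMD$ is diagonally dominant, so the solver can be applied to $M$ after a diagonal scaling.

The operator $S=M^{-1}H=(d-T)^{-1}T$ is self-adjoint for the scalar product defined by $M$. Its eigenvalues are the numbers $\lambda/(d-\lambda)$, where $\lambda$ is an eigenvalue of $T$. By Proposition~\ref{prop:gap}, its kernel is $\Lin$ and its other eigenvalues have modulus in $[c,d]$. Let $\nr{\cdot}_*$ be the distance to $\Lin$ in the norm $\nr{\cdot}_M$, and let $z^*$ be a solution of $Hz^*=\tau\bar g$.

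Given an approximation $z$, put $\zeta=z^*-z$. The residual $H\zeta=\tau\bar g-Hz$ is known. One call to the solver gives an approximation $x_1$ of $S\zeta$, and a second call gives an approximation $x_2$ of $Sx_1$. They satisfy
\[ \nr{x_2-S^2\zeta}_M\leq3\sigma d^2\nr{\zeta}_* . \]
Replacing $z$ by $z+x_2/d^2$ therefore multiplies $\nr{\zeta}_*$ by at most $1-c^2/d^2+3\sigma$. We take for $\sigma$ a small constant and start from $z=0$. The norm $\nr{H\zeta}_{M^{-1}}=\nr{S\zeta}_M$ is comparable to $\nr{\zeta}_*$, so after $j$ iterations it is at most $C(1-c)^j\nr{\tau\bar g}_{M^{-1}}$.

It remains to compare this norm with the Euclidean norm. If the facets $F_i$ and $F_j$ share a point $x$, then $2r\leq x\cdot(\n_i+\n_j)\leq R\nr{\n_i+\n_j}$. Hence
\[ \sin\theta_{ij}=\tfrac12\nr{\n_i-\n_j}\,\nr{\n_i+\n_j}\geq c\varrho, \]
and $H_{ij}\leq C/\varrho$. The eigenvalues of $M$ thus lie between $c\kappa$ and $CN/\varrho$. After $C\Lambda$ iterations, all the coordinates of the residual are at most $\xi\kappa$ in absolute value. Each iteration takes expected time $CN^{\lfloor d/2\rfloor}\log^3N$.
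\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Divide the segment from $A(\one)$ to $a$ into a bounded number of pieces of $\ell^1$ length at most $\delta_0/4$. Starting from $\one$, run one round toward each subdivision point in turn. By Proposition~\ref{prop:round}, a round that starts with error at most $\delta_0$ ends with error at most $3\delta_0/4$. The error with respect to the next target is then at most $\delta_0$. In this way we reach an admissible vector $h$ with $\nr{A(h)-a}_1\leq\delta_0$.

We then run rounds with target $a$ as long as the error exceeds $\eta$. Since $\eta\geq2^{-\Lambda}$, each of them multiplies the error by at most $3/4$. In total there are at most $C\log(1/\eta)$ rounds, each made of $J\leq C\Lambda^2/c_0$ steps. By \S\ref{subsec:cost}, a step takes expected time $CN^{\lfloor d/2\rfloor}\Lambda^4$. \qed

\subsection{Random normal measurements}
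Measured normals can be arbitrarily close to each other. This has no effect on the running time if the goal is a Hausdorff approximation.

\begin{corollary}\label{cor:haus}
Let $\mu$ be a probability measure on the unit sphere with $N$ atoms and no other mass, with zero mean and rotundity at least $\vartheta>0$. Let $K$ be a polytope with surface area measure $\mu$. Given $\eta\in(0,\frac12)$, one can compute a polytope $L$ such that $\min_x\dH(K+x,L)\leq\eta$ in expected time $\const(d,\vartheta)\,N^{\lfloor d/2\rfloor}\log^7(N/\eta)$.
\end{corollary}

\begin{proof}
Write $\mu=\sum_ia_i\delta_{\n_i}$. Put $\varrho=c'\eta^d/N^2$, where $c'=c'(d,\vartheta)$ is small. For each coordinate, sort the normals and cut the list at every gap larger than $2\varrho$. Group together the normals that are never separated by a cut. A group has diameter at most $2\sqrt dN\varrho$, so its barycenter has norm at least $1-2dN^2\varrho^2\geq1-\varrho/2$. The barycenters of two different groups are at distance more than $2\varrho$.

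Replace each group by a single atom, whose vector $a'\n'$ is the sum of the vectors $a_i\n_i$ of the group, and normalize the total mass. The new measure has zero mean and its normals are $\varrho$-separated. It is within $CN\varrho$ of $\mu$ for the distance $\dbL$, and so its rotundity is at least $\vartheta/2$. Apply Theorem~\ref{th:main} to it with accuracy $c'\eta^d$, and conclude with the two theorems of \S\ref{subsec:rotund}.
\end{proof}

In \cite[Theorem 4.1]{am}, a convex body $K$ is approximated by the polytope whose surface area measure is a recentered empirical measure of $N$ random normals. This measure is computed in linear time. On the event of high probability considered there, its rotundity is at least half that of $K$. By Corollary~\ref{cor:haus}, the whole reconstruction can then be carried out in near-linear time in dimension three.

\section{Special case: unbounded polyhedra and optimal transport}
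\label{sec:ot}

Alexandrov's version of Minkowski's problem for unbounded polyhedra prescribes the areas of the projections of the facets on a convex domain. In this setting the total mass is conserved, and the proof becomes shorter. It also allows a density.

Let $\Omega\subseteq\Rsp^{d-1}$ be a convex polytope with at most $N$ facets, such that $\B(0,r)\subseteq\Omega\subseteq\B(0,1)$. Let $\omega$ be a continuous log-concave probability density on $\Omega$, with $\omega_0\leq\omega\leq1/\omega_0$. We assume that its integrals over simplices of dimension $d-1$ and $d-2$ can be computed in constant time, as is the case for the uniform density. Let $x_1,\dots,x_N\in\B(0,1)$ be at mutual distance at least $\varrho$, with $\varrho\leq1$. In this section we put
\[ F_i(h)=\{y\in\Omega;\ x_i\cdot y-h_i\geq x_j\cdot y-h_j\text{ for all }j\},\qquad A_i(h)=\int_{F_i(h)}\omega . \]
The map that sends $F_i(h)$ to $x_i$ is the optimal transport, for the quadratic cost, from $\omega$ to $\sum_iA_i(h)\delta_{x_i}$ \cite{aha}.

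\begin{theorem}\label{th:ot}
Let $a\in\Rsp^N$ be a probability vector, let $\eta\in(0,\frac12)$, and put $\Lambda=\log(N/(r\varrho\omega_0\eta))$. One can compute $h$ such that $\nr{A(h)-a}_1\leq\eta$ in at most $C\Lambda^2\log(1/\eta)$ Newton steps, and in expected time at most $CN^{\lfloor d/2\rfloor}\Lambda^7$. For a planar domain $\Omega$ this bound is $CN\Lambda^7$.
\end{theorem}

\begin{proof}
We enlarge $\Lambda$ as before, so that $1/r$ and $1/\omega_0$ are also at most $2^\Lambda$, and we keep the parameters \eqref{eq:param}. We now put $\mean(g)=\sum_ig_i$. We call target any probability vector, and we call $h$ admissible if $A_i(h)\geq\kappa$ for all $i$. The proof of Proposition~\ref{prop:round} and the outer loop use only Lemma~\ref{lem:step}. It is therefore enough to give a starting point, to define a step for which this lemma holds, and to bound its cost.

\smallskip
\emph{Starting point.} Let $h^\circ_i=r\nr{x_i}^2/4$. The cells $F_i(h^\circ)$ are the Voronoi cells in $\Omega$ of the points $rx_i/2$. Each of them contains a ball of radius $r\varrho/4$, so $h^\circ$ is admissible.

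\smallskip
\emph{Linearization.} At an admissible $h$, the map $A$ is differentiable and $-H$ is the Laplacian of the graph with weights $H_{ij}=\nr{x_i-x_j}^{-1}\int_{F_i\cap F_j}\omega$, see \cite{glsy,kmt}. Lemma~\ref{lem:onesided} holds with the same proof, the Brunn--Minkowski inequality being replaced by the Pr\'ekopa--Leindler inequality. The coordinates of $A+Hz-A(h+z)$ add up to zero. Hence, whenever $|Hz|\leq A$,
\begin{equation}\label{eq:otquad}
\nr{A(h+z)-A-Hz}_1\leq2\sum_i\frac{(Hz)_i^2}{A_i}.
\end{equation}

\smallskip
\emph{The step.} Put $\bar g=g-\mean(g)A$, and compute $z$ with $|Hz-\tau\bar g|\leq\xi A$. Estimate \eqref{eq:tildeA} for $\tilde A=A(h+z)$ follows from \eqref{eq:otquad} as before. Then put
\[ \varphi(y)=\max_j\,(x_j\cdot y-h_j-z_j),\qquad\tilde h_i=\max_{y\in\Omega}\,(x_i\cdot y-\varphi(y)), \]
and return $h'=(1-\gamma')\tilde h+\gamma'h^\circ$, where $\gamma'=\gamma/\Lambda$.

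On $\Omega$ we have $\varphi(y)=\max_j(x_j\cdot y-\tilde h_j)$. The cells $F_i(\tilde h)$ are non-empty and contain the cells $F_i(h+z)$, so $A(\tilde h)=\tilde A$. Moreover
\[ F_i(h')\supseteq(1-\gamma')F_i(\tilde h)+\gamma'F_i(h^\circ). \]
Thus $F_i(h')$ contains a ball of radius $\gamma'r\varrho/4$, and $A_i'\geq\kappa$. The Pr\'ekopa--Leindler inequality gives
\[ A_i'\geq\tilde A_i^{1-\gamma'}\kappa^{\gamma'}\geq(1-C\gamma)\tilde A_i . \]
Since $A'$ and $\tilde A$ are probability vectors, this implies $\nr{A'-\tilde A}_1\leq C\gamma$. Together with \eqref{eq:tildeA}, these facts give the three assertions of Lemma~\ref{lem:step}.

\smallskip
\emph{Cost.} The cells are the projections of the lower facets of the epigraph of $\varphi$ over $\Omega$, which is a polyhedron of $\Rsp^d$ with at most $2N$ facets. The number $\tilde h_i$ is the value of its support function at $(x_i,-1)$. The geometric operations therefore cost the same as in \S\ref{subsec:cost}.

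The weights $H_{ij}$ are at most $C/(\omega_0\varrho)$. Split the cells into two non-empty families. Each family has volume at least $\kappa\omega_0$. By the isoperimetric inequality in a convex set of diameter at most two \cite{ls}, their common boundary has area at least $c\kappa\omega_0$. So every cut of the graph contains an edge of weight at least $c\kappa\omega_0^2/N^2$, and there is a spanning tree made of such edges. The non-zero eigenvalues of $-H$ thus lie between $2^{-C\Lambda}$ and $2^{C\Lambda}$, and its kernel is spanned by $\one$. One call to the solver with $\sigma=2^{-C\Lambda}$ produces $z$.
\end{proof}

\section{Discussion}

We have shown that Minkowski's problem can be solved with a polylogarithmic number of Newton steps. The bound comes from measuring the error of a step in the $\ell^1$ norm, where it is quadratic with a uniform constant, and from letting facets disappear. Near the solution no continuation is needed. If $h$ is regular and $\nr{A(h)-a}_1\leq c\min_ia_i$, then by Theorem~\ref{th:quad} the full Newton step leaves an error of at most $C\nr{A(h)-a}_1^2/\min_ia_i$, where $c$ and $C$ depend only on $d$, $r$ and $R$.

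Our result is a worst-case bound. We have not optimized the exponent of $\Lambda$ or the constants, and we have not implemented the algorithm. The analysis tolerates errors of size $2^{-C\Lambda}$ in the linear systems, but we have not carried out a bit-complexity analysis, and the running times are claimed only in the real RAM model.

Two questions remain open. The first is whether the damped Newton method of \cite{kmt}, which keeps all the cells alive, also needs only a polylogarithmic number of steps in the worst case. The second concerns densities that are not log-concave, and other transport costs. For these Lemma~\ref{lem:onesided} is no longer available. The argument of \S\ref{subsec:round}, however, only needs a step with the properties of Lemma~\ref{lem:step}, so the main task is to find a replacement for \eqref{eq:otquad}.

\end{document}
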